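\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathsf{D}}
\newcommand{\Dfd}{\mathsf{D}_{\rm fd}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ga}{\Gamma}
\newcommand{\hPi}{\widehat{\Pi}}
\newcommand{\Lo}{\otimes^{\mathbf L}}
\newcommand{\add}{\operatorname{\mathsf{add}}}
\newcommand{\per}{\operatorname{\mathsf{per}}}
\newcommand{\thick}{\operatorname{\mathsf{thick}}}
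\newcommand{\silt}{\operatorname{silt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\RHom}{\mathbf{R}\!\operatorname{Hom}}
\newcommand{\Stab}{\operatorname{Stab}}

\begin{document}
\title[Silting objects in non-Dynkin type]{Silting objects and spherical twists over preprojective algebras of non-Dynkin type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the silting objects over the complete preprojective algebra of any connected non-Dynkin quiver: they correspond bijectively to pairs consisting of a braid and a shift. Without completion, we prove the same for extended Dynkin quivers, and for gradable silting objects in general. We also show that, for every such quiver, each spherical object is obtained from a simple module by spherical twists. It follows that the stability space of every Kleinian singularity is connected and contractible.
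\end{abstract}
\maketitle

\section{Introduction}

The derived preprojective algebra $\Ga$ of an acyclic quiver $Q$ has a $2$-spherical simple module $S_i$ at each vertex, and the twist functors of these modules give an action of the braid group $B_Q$ on $\D(\Ga)$. Mizuno and Yang \cite{MY} realised the twists as tensor functors and related them to silting mutation. In this way they attached a silting object $I_a$ to each $a\in B_Q$. For a Dynkin quiver, they proved that $a\mapsto I_a$ is a bijection onto $\silt\Ga$ and that the action is faithful. Their proof rests on silting-discreteness, which fails for all other quivers.

This paper treats the other quivers. Let $Q$ be connected and non-Dynkin, so that $\Ga$ is quasi-isomorphic to the preprojective algebra $\Pi$. Let $\hPi$ be the completion of $\Pi$ with respect to path length, and let $\cD\subset\D(\Ga)$ be the thick subcategory generated by the $S_i$. The shift no longer comes from a braid, and our main result says that it is the only new feature.

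\begin{theorem}[{Theorems \ref{thm:semibrick}, \ref{thm:hearts}, \ref{thm:silting} and Corollaries \ref{cor:spherical}, \ref{cor:stab}}]\label{thm:main}
Let $Q$ be a connected acyclic non-Dynkin quiver, and work over an arbitrary field.
\begin{itemize}
\item[(1)] The map $B_Q\times\Z\to\silt\hPi$, $(a,n)\mapsto (I_a\Lo_\Pi\hPi)[n]$, is bijective.
\item[(2)] The map $B_Q\times\Z\to\silt\Ga$, $(a,n)\mapsto I_a[n]$, is injective, and its image consists of the classes of gradable silting objects. It is bijective if $Q$ is extended Dynkin. For any $Q$, every silting object induces the same t-structure on $\Dfd(\Ga)$ as exactly one $I_a[n]$.
\item[(3)] The group $B_Q\times\Z$ acts simply transitively on the bounded t-structures of $\cD$ with length heart. In particular it acts faithfully.
\item[(4)] If $X\in\cD$ has no negative self-extensions and $\End(X)$ is a division ring, then some braid takes $X$ to a shift of a module. Every $2$-spherical object of $\Dfd(\Ga)$ lies in the $B_Q$-orbit of some $S_i$.
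\item[(5)] If $Q$ is extended Dynkin and the field is $\mathbb{C}$, then the space of stability conditions on $\cD$ with the support property is connected and contractible.
\end{itemize}
\end{theorem}

One case is left open. For wild $Q$, we do not know whether the uncompleted algebra has a silting object which is not equivalent to a gradable one; see Remark \ref{rem:open}.

In Dynkin type, spherical objects were classified in \cite{BDL,HW1}. In type $\widetilde{A}$ they were classified by Ishii and Uehara \cite{IU}, and the stability space was shown to be connected and simply connected in \cite{IUU}. The survey \cite{HW2} discusses the difficulty of extending that method to other Kleinian singularities. Two-term silting complexes in extended Dynkin type were classified in \cite{KM}. To our knowledge, the surjectivity and transitivity statements of Theorem \ref{thm:main}, part (4), and the connectedness in part (5) are new in types $\widetilde D$, $\widetilde E$ and for general wild quivers.

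Faithfulness was proved in type $A$ in \cite{ST}, in Dynkin type in \cite{BT} and in type $\widetilde A$ in \cite{IUU}. Two recent preprints of OpenAI \cite{O1,O2} prove the $K(\pi,1)$ conjecture and the parabolic intersection conjecture for all Artin groups. They use zigzag algebras with added framing vertices, and \cite{O2} shows in particular that a framing projective has trivial stabiliser. This is a framed form of the injectivity in Theorem \ref{thm:main}, for which we therefore claim no priority. We include a short proof of the form that we need.

Our method is also indebted to \cite{O1,O2}. We take from there the idea of measuring the top cohomology of a complex by a vector which is harmonic on a Dynkin subdiagram. Convex combinations of dimension vectors of submodules, and a Hom argument which simplifies the lower cohomologies one at a time, occur in \cite{O1} as well. Those papers work inside the orbit of the frame, and the filtration argument of \cite{O1} allows the height to have local minima. A classification has to exclude local minima in every orbit. This is done in Proposition \ref{prop:nonempty}, which is the main new step. The use of negative self-extensions to compare top and bottom cohomology follows \cite{HW1}.

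Section \ref{s:prelim} fixes notation and collects facts on twists along Dynkin subdiagrams. Theorem \ref{thm:main} is proved in Section \ref{s:main}.

\subsection*{Notation and convention}
We fix a field $K$ and write $D=\Hom_K(-,K)$. Modules are right modules. The quiver $Q$ is finite, connected, acyclic and non-Dynkin, with $m_{ij}$ edges between the vertices $i\neq j$. The group $B=B_Q$ has generators $a_i$ ($i\in Q_0$) and relations
\[
a_ia_j=a_ja_i\ \text{ if }m_{ij}=0,\qquad a_ia_ja_i=a_ja_ia_j\ \text{ if }m_{ij}=1.
\]
No relation is imposed if $m_{ij}\geq2$.

The space $V=\R^{Q_0}$ has basis $(\alpha_i)$ and the symmetric form with $(\alpha_i,\alpha_i)=2$ and $(\alpha_i,\alpha_j)=-m_{ij}$. Let $s_i$ be the reflection in $\alpha_i$. Vectors are compared coordinatewise, and $|v|$ is the sum of the coordinates of $v$. A subset $J\subset Q_0$ is \emph{Dynkin} if the form is positive definite on $V_J=\R^J$; it may be empty or disconnected. We write $W_J$, $B_J$ and $B_J^+$ for its Weyl group, braid group and positive braid monoid, and $a_w\in B_J^+$ for the lift of a reduced expression of $w\in W_J$.

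\section{Preliminaries}\label{s:prelim}

\subsection{Preprojective algebras}\label{ss:preproj}
We identify $\D(\Ga)$ with $\D(\Pi)$. The algebra $\Pi$ is infinite-dimensional. The category $\Dfd(\Pi)$ of complexes with finite-dimensional total cohomology is contained in $\per\Pi$, and
\begin{equation}\label{eq:CY}
D\Hom(X,Y)\cong\Hom(Y,X[2])\qquad(X\in\Dfd(\Pi),\ Y\in\D(\Pi));
\end{equation}
see \cite[Sections 2.4 and 3.1]{MY}. Let $\cA$ be the category of finite-dimensional nilpotent modules. It is the heart of the standard t-structure $(\cD^{\leq0},\cD^{\geq0})$ on $\cD$. We write $\cD^{[p,q]}=\cD^{\geq p}\cap\cD^{\leq q}$, and $\tau_{\leq k}$, $\tau_{\geq k}$ for the truncations.

For $M,N\in\cA$, let $[M]\in V$ be the dimension vector, and let $\hom$ and $\ext^1$ denote dimensions. By \eqref{eq:CY}, $\ext^1(M,N)=\ext^1(N,M)$, and the Euler form is
\begin{equation}\label{eq:Euler}
([M],[N])=\hom(M,N)-\ext^1(M,N)+\hom(N,M).
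\end{equation}
Objects $X,Y\in\cD$ are \emph{orthogonal}, written $X\perp Y$, if $\RHom(X,Y)=0$. This relation is symmetric. Let $\cA_J\subset\cA$ consist of the modules supported on $J$. A module is \emph{$J$-socle-free} if it has no submodule $S_j$ with $j\in J$.

We grade $\Pi$ by path length. An object of $\per\Pi$ is \emph{gradable} if it is isomorphic to a bounded complex of finitely generated graded projective modules with differentials of degree zero. Gradable objects, and all objects of $\per\hPi$, are represented by minimal complexes. This gives the following form of Nakayama's lemma.

\begin{lemma}\label{lem:Nakayama}
Let $T$ be a gradable object of $\per\Pi$, or any object of $\per\hPi$. If $\Hom(T,S_j[m])=0$ for all $j$ and all $m\neq0$, then $T$ is isomorphic to a finitely generated projective module.
\end{lemma}

The $S_i$ are the only simple $\hPi$-modules. Completing the graded projective resolution of $S_i$ \cite[Section 3.1]{MY} gives its projective resolution over $\hPi$. Hence $\Dfd(\hPi)$ is identified with $\cD$, and the $S_i$ remain $2$-spherical over $\hPi$; compare \cite[Section III.1]{BIRS}.

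\subsection{Silting objects and hearts}\label{ss:silting}
Let $\Lambda$ be $\Pi$ or $\hPi$. An object $T\in\per\Lambda$ is \emph{silting} if $\thick(T)=\per\Lambda$ and $\Hom(T,T[m])=0$ for $m>0$. Silting objects with the same additive closure are \emph{equivalent}, and $\silt\Lambda$ is the set of equivalence classes \cite{AI}. A projective module which is silting is a generator, so it is equivalent to $\Lambda$.

If $T$ is silting, then $\RHom(T,-)$ identifies $\D(\Lambda)$ with the derived category of a dg algebra having no cohomology in positive degrees \cite{K}. So $T$ defines a bounded t-structure on $\Dfd(\Lambda)$, with heart
\[
\cH_T=\{Y\in\Dfd(\Lambda)\mid\Hom(T,Y[m])=0\text{ for all }m\neq0\}.
\]
This is a \emph{length heart}, meaning that its objects have finite length, because $\Hom(T,-)$ is exact and faithful on it. We will use the standard fact that if one heart of a bounded t-structure contains another, then they are equal.

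\subsection{Twist functors and torsion pairs}
By \cite[Theorem 1.1]{MY}, the group $B$ acts on $\D(\Pi)$. We let $a_i$ act on the left as the twist along $S_i$, so that there are triangles
\begin{equation}\label{eq:twist}
\begin{gathered}
\RHom(S_i,Y)\otimes S_i\to Y\to a_iY\to,\\
a_i^{-1}Y\to Y\to D\RHom(Y,S_i)\otimes S_i\to
\end{gathered}
\end{equation}
for $Y\in\per\Pi$. Since $a_i^{-1}\cong-\Lo_\Ga I_i$, the silting object $I_a$ of \cite{MY} is
\[
I_a\cong a^{-1}\Pi .
\]
The triangles \eqref{eq:twist} can be formed in the graded setting, so $B$ preserves gradability. The same triangles describe the twist autoequivalences of $\D(\hPi)$, and they are preserved by $-\Lo_\Pi\hPi$. Thus $I_a\Lo_\Pi\hPi\cong a^{-1}\hPi$. We also read off the following facts for $Y\in\cD$.
\begin{itemize}
\item[(T1)] We have $a_i^{\pm1}S_i\cong S_i[\mp1]$, and $a_i^{\pm1}S_j\in\cA_{\{i,j\}}$ for $j\neq i$. Hence $a_i$ preserves each $\cD^{\geq k}$, and $a_i^{-1}$ preserves each $\cD^{\leq k}$.
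\item[(T2)] The functor $a_i$ acts on classes as $s_i$. The map $H^kY\to H^k(a_iY)$ has kernel and cokernel in $\add S_i$. If $Y\perp S_i$, then $a_iY\cong Y$.
\end{itemize}

For the rest of this subsection, $J$ is Dynkin. The closed Weyl chambers
\[
C_w=\{\theta\in V_J^*\mid\theta(w\alpha_j)\geq0\text{ for all }j\in J\}\qquad(w\in W_J)
\]
cover $V_J^*$. The next lemma is a version of well-known results; compare \cite{BKT}.

\begin{lemma}\label{lem:torsion}
Let $w\in W_J$. Then $a_w\cA\subset\cD^{[0,1]}$, and there is a torsion pair $(\cT_w,\cF_w)$ in $\cA$ with $\cT_w\subset\cA_J$ whose torsion radical $t_w$ has the following properties.
\begin{itemize}
\item[(1)] For $Y\in\cD$ and $k\in\Z$, there is an exact sequence in the heart $a_w\cA$
\[
0\to H^kY/t_wH^kY\to a_wH^k(a_w^{-1}Y)\to(t_wH^{k+1}Y)[-1]\to0.
\]
\item[(2)] If $\theta\in C_w$ and $M\in\cA_J$ is a submodule of $N\in\cA$, then $\theta[t_wN]\leq\theta[M]$.
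\end{itemize}
\end{lemma}
\begin{proof}
Suppose that $a_w\cA\subset\cD^{[0,1]}$. Then $a_w\cA$ is the tilt \cite{HRS} of $\cA$ at the torsion pair $\cT_w=\cA\cap a_w\cA[1]$, $\cF_w=\cA\cap a_w\cA$, and (1) is the usual description of cohomology in a tilted heart. By (T2), $\cT_w\subset\cA_J$.

We prove the inclusion by induction on $\ell(w)$. Let $\ell(ws_j)>\ell(w)$. The simple object $a_wS_j$ of $a_w\cA$ lies in $\cF_w$ or in $\cT_w[-1]$. Its class $w\alpha_j$ is positive, so it lies in $\cF_w$. By (T1), $a_wa_jS_j\in\cA[-1]$, and $a_wa_jS_l\in a_w\cA$ for $l\neq j$. Hence $a_{ws_j}\cA\subset\cD^{[0,1]}$.

For (2), note that $\theta\geq0$ on $a_w\cA_J$. So $\theta\geq0$ on $\cF_w\cap\cA_J$ and $\theta\leq0$ on $\cT_w$. Put $M'=M\cap t_wN$. Then $M/M'\in\cF_w$ and $t_wN/M'\in\cT_w$, whence $\theta[t_wN]\leq\theta[M']\leq\theta[M]$.
\end{proof}

\begin{lemma}\label{lem:raise}
\begin{itemize}
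\item[(1)] Let $Y\in\cD^{\leq0}$. If $a_iY\in\cD^{\leq0}$, then $\Hom(H^0Y,S_i)=0$. If $\Hom(H^0Y,S_j)=0$ for all $j\in J$, then $a_wY\in\cD^{\leq0}$ for all $w\in W_J$.
\item[(2)] Let $Y\in\cD^{\geq k}$. If $H^kY$ is $J$-socle-free, then so is $H^k(a_iY)$ for $i\in J$.
\item[(3)] Let $Y_0\in\cD^{\geq k}$. Define $Y_r=a_{j_r}Y_{r-1}$, where $j_r\in J$ is any vertex such that $S_{j_r}$ embeds in $H^kY_{r-1}$. Then $s_{j_r}\cdots s_{j_1}$ is reduced. So the process stops at some $a_wY_0$ whose $k$-th cohomology is $J$-socle-free.
\end{itemize}
\end{lemma}
\begin{proof}
(1) The first claim follows from $\Hom(Y,S_i)\cong\Hom(a_iY,S_i[-1])$. For the second, we have $a_wY\in\cD^{\leq1}$. Lemma \ref{lem:torsion}(1), applied to $a_wY$ with $k=1$, shows that $N=H^1(a_wY)$ lies in $\cT_w$. If $N\neq0$, then the map $a_wY\to N[-1]$ yields a nonzero map from $Y$ to $a_w^{-1}N[-1]\in\cA_J$. This contradicts the assumption.

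(2) For $j\in J$ we have $\Hom(S_j,H^k(a_iY))\cong\Hom(a_i^{-1}S_j,Y[k])$. This vanishes, since $a_i^{-1}S_j$ lies in $\cA_J$ or equals $S_i[1]$.

(3) Suppose that $Y_{r-1}=a_wY_0$ and $\ell(s_jw)<\ell(w)$. Then $Y_{r-1}=a_jY'$ with $Y'\in\cD^{\geq k}$. So $\Hom(S_j,Y_{r-1}[k])\cong\Hom(S_j[1],Y'[k])=0$, and $j_r\neq j$.
\end{proof}

By \cite{BS}, every element of $B_J$ has the form $p'p^{-1}$ with $p,p'\in B_J^+$. Moreover $B_J^+$ is cancellative and has least common left multiples.

\begin{lemma}\label{lem:join}
Let $Y\in\cD$ and $c,c'\in B_J$, with $cY,c'Y\in\cD^{\leq0}$. Then there are $b,b'\in B_J^+$ such that $bc=b'c'$ and $bcY\in\cD^{\leq0}$.
\end{lemma}
\begin{proof}
Write $c'c^{-1}=p'p^{-1}$ and replace $Y$ by $p^{-1}cY$. It is then enough to show that if $p,p'\in B_J^+$ and $pY,p'Y\in\cD^{\leq0}$, then $mY\in\cD^{\leq0}$ for their least common left multiple $m$. We use induction on the length of $m$, for all $Y$ at once, and may assume that $p,p'\neq1$.

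If $p$ and $p'$ have a common right divisor $a_i$, we cancel it and apply the induction hypothesis to $a_iY$. Otherwise, let $a_i$ and $a_j$ be right divisors of $p$ and $p'$ respectively. By (T1), the objects $Y$, $a_iY$ and $a_jY$ lie in $\cD^{\leq0}$. The least common multiple $\Delta$ of $a_i$ and $a_j$ lifts the longest element of $W_{\{i,j\}}$, so $\Delta Y\in\cD^{\leq0}$ by Lemma \ref{lem:raise}(1). The first case now applies to the pairs $(p,\Delta)$ and $(p',\Delta)$, whose least common multiples $q$ and $q'$ divide $m$. It then applies to $(q,q')$, whose least common multiple is $m$.
\end{proof}

\subsection{Antidominant vectors}
A vector $h\in V$ is \emph{antidominant} if $h\geq0$ and $(h,\alpha_i)\leq0$ for all $i$.

\begin{lemma}\label{lem:minorant}
Let $x\in\Z_{\geq0}^{Q_0}$. There is a largest antidominant vector $h\leq x$. The support $J$ of $x-h$ is Dynkin, and $(h,\alpha_j)=0$ for $j\in J$. Moreover $|h|\in\frac1d\Z$ for an integer $d$ depending only on $Q$.
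\end{lemma}
\begin{proof}
The antidominant vectors below $x$ form a nonempty compact set which is closed under coordinatewise maxima. So $h$ exists. If $J$ were not Dynkin, it would contain an extended Dynkin subgraph. The minimal imaginary root $\delta$ of this subgraph is antidominant, and $h+\varepsilon\delta$ would contradict maximality. If $(h,\alpha_j)<0$ for some $j\in J$, then $h+\varepsilon\alpha_j$ would contradict maximality. Finally, $x-h\in V_J$ has integral pairing with each $\alpha_j$, $j\in J$. So we can take for $d$ the product of the Cartan determinants of all Dynkin subsets.
\end{proof}

\section{Main results}\label{s:main}

\subsection{Semibrick complexes and twist functors}\label{ss:semibrick}
We call $X\in\cD$ a \emph{semibrick complex} if $\End(X)$ is semisimple and $\Hom(X,X[m])=0$ for $m<0$. We call $X\neq0$ \emph{connected} if it is not a direct sum of two nonzero orthogonal objects. Both properties are preserved by autoequivalences.

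\begin{theorem}\label{thm:semibrick}
For each connected semibrick complex $X\in\cD$, there are $g\in B$ and $n\in\Z$ such that $gX\in\cA[n]$.
\end{theorem}

The proof needs several preliminary results. The first is the only place where the semibrick condition is used.

\begin{lemma}\label{lem:vanishing}
Let $Y\in\cD^{\leq0}$ be a semibrick complex, let $N=H^0Y$, and let $k<0$. If $H^lY\perp N$ for all $l<k$, then $\Hom(N,H^kY)=0=\Ext^1(N,H^kY)$.
\end{lemma}
\begin{proof}
Let $m\in\{k,k+1\}$. Since $N\perp\tau_{<k}Y$, we have
\[
\Hom(N,(H^kY)[m-k])\cong\Hom(N,(\tau_{\leq k}Y)[m]).
\]
Consider the natural maps
\[
\Hom(N,(\tau_{\leq k}Y)[m])\to\Hom(N,Y[m])\to\Hom(Y,Y[m]).
\]
The first is injective, because $(\tau_{>k}Y)[m-1]\in\cD^{\geq1}$. An element in the kernel of the second factors through $(\tau_{<0}Y)[1]\in\cD^{\leq-2}$. It therefore factors through $(\tau_{\leq m-2}Y)[m]$, which is orthogonal to $N$. So the second map is injective too.

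If $m<0$, then $\Hom(Y,Y[m])=0$ and we are done. If $m=0$, an element $e$ of the image has the form $Y\to N\to\tau_{\leq-1}Y\to Y$. As $\Hom(\tau_{\leq-1}Y,N)=0$, we get $e\End(Y)e=0$. Semisimplicity gives $e=0$.
\end{proof}

Now fix a connected semibrick complex $X$ and an integer $L\geq1$, and assume that
\begin{equation}\label{eq:star}
gX\notin\cA\quad\text{for all }g\in B.
\end{equation}
We call $g\in B$ \emph{admissible} if $gX\in\cD^{[-L,0]}$. For such $g$ put $x(g)=[H^0(gX)]$. The \emph{height} $h(g)$ is the largest antidominant vector below $x(g)$, and $J(g)$ is the support of $x(g)-h(g)$.

\begin{definition}
Let $h$ be antidominant, and let $J$ be a Dynkin subset with $(h,\alpha_j)=0$ for all $j\in J$. A \emph{cell} of type $J$ and height $h$ is a coset $R=B_Jg$ such that $g$ is admissible and $x(g)-h\in V_J$. By (T2), the vector
\[
y(g')=x(g')-h
\]
then lies in $V_J$ for every admissible $g'\in R$. The \emph{lower part} $R^-$ is the set of admissible $g'\in R$ such that
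\begin{itemize}
\item[-] $y(g')$ has a negative coordinate, in the case $h\neq0$;
\item[-] $x(g')=0$, in the case $h=0$.
\end{itemize}
An admissible $g'\in R$ is \emph{high} if $H^{-L}(g'X)$ is $J$-socle-free.
\end{definition}

By Lemma \ref{lem:minorant}, each admissible $g$ lies in the cell $R(g)=B_{J(g)}g$ of height $h(g)$.

\begin{lemma}\label{lem:cell}
Let $R$ be a cell of type $J$ and height $h$, and let $g\in R$ be admissible.
\begin{itemize}
\item[(1)] We have $h(g)\leq h$. If $h\neq0$, then $h(g)\neq h$ if and only if $g\in R^-$.
\item[(2)] There is $w\in W_J$ such that $a_wg$ is high.
\item[(3)] Suppose that $g$ is high, and put $N=H^0(gX)$. For $\theta\in V_J^*$ define
\[
F_g(\theta)=\max\{\theta(y(g)-[M])\mid M\subset N,\ M\in\cA_J\}.
\]
Then for all $w\in W_J$ the element $a_w^{-1}g$ is admissible, and
\begin{equation}\label{eq:F}
F_g(\theta)=\sum_{j\in J}\theta(w\alpha_j)\,y(a_w^{-1}g)_j\qquad(\theta\in C_w).
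\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
(1) Put $v=h(g)-h$. The positive part $v_+$ of $v$ lies in $V_J$, and $(v,\alpha_j)\leq0$ for $j\in J$. So $(v_+,v_+)\leq(v,v_+)\leq0$, which gives $v_+=0$. By maximality of $h(g)$, we have $h(g)\geq h$ exactly when $x(g)\geq h$.

(2) Apply Lemma \ref{lem:raise}(3) to $gX$ with $k=-L$. At each step there is no nonzero map from $H^0$ to $H^{-L}$, by Lemma \ref{lem:vanishing}. So a simple submodule $S_j$ of $H^{-L}$ is not a quotient of $H^0$. By Lemma \ref{lem:raise}(1) and (T1), applying $a_j$ preserves admissibility.

(3) We have $t_wH^{-L}(gX)=0$. By Lemma \ref{lem:torsion}(1), $a_w^{-1}g$ is admissible and $x(a_w^{-1}g)=w^{-1}[N/t_wN]$. Since $W_J$ fixes $h$, this gives $y(g)-[t_wN]=w\,y(a_w^{-1}g)$. By Lemma \ref{lem:torsion}(2), the maximum defining $F_g(\theta)$ is attained at $M=t_wN$.
\end{proof}

\begin{proposition}\label{prop:nonempty}
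The lower part of every cell is nonempty.
\end{proposition}
\begin{proof}
Let $R$ have type $J$ and height $h$. First let $h=0$, and choose a high $g\in R$. Then $N=H^0(gX)$ lies in $\cA_J$. If $w$ is the longest element of $W_J$, then $x(a_w^{-1}g)=w^{-1}[N/t_wN]$ is both nonnegative and nonpositive. So $a_w^{-1}g\in R^-$.

Now let $h\neq0$. We use induction on $|J|$, and suppose that $R^-=\varnothing$.

\emph{Step 1.} We claim that $y(g)_j>0$ for all admissible $g\in R$ and all $j\in J$. Otherwise $y(g)_j=0$ for some $g$ and $j$. Then $B_{J\setminus\{j\}}g$ is a cell of height $h$. Its lower part is nonempty by induction, and is contained in $R^-$. This proves the claim.

It follows from \eqref{eq:F} that $F_g(\theta)>0$ whenever $g$ is high and $\theta\neq0$. By separation of convex sets, for high $g$ we obtain
\begin{equation}\label{eq:interior}
y(g)\in\text{the interior in $V_J$ of }\operatorname{conv}\{[M]\mid M\subset H^0(gX),\ M\in\cA_J\}.
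\end{equation}
For $J=\varnothing$ this is trivially true.

\emph{Step 2.} For admissible $g\in R$, let $k(g)$ be the largest $k\in[-L,0]$ such that every $H^l(gX)$ with $l<k$ is orthogonal to $H^0(gX)$ and to all $S_j$, $j\in J$. Choose $g$ with $k=k(g)$ maximal.

If $k=0$, then $gX$ is the direct sum of the orthogonal objects $\tau_{<0}(gX)$ and $H^0(gX)$. The first is nonzero by \eqref{eq:star}, and the second is nonzero because $x(g)\geq h\neq0$. This contradicts connectedness, so $k<0$.

We show that $g$ can be chosen with $H^k(gX)$ $J$-socle-free. Suppose that $S_j\subset H^k(gX)$ for some $j\in J$. Lemma \ref{lem:vanishing} gives $\Hom(H^0(gX),S_j)=0$, so $a_jg$ is admissible. The twist $a_j$ fixes $\tau_{<k}(gX)$ by (T2), and it preserves $\cD^{\geq k}$. Hence
\[
\tau_{<k}(a_jgX)\cong\tau_{<k}(gX),\qquad\tau_{\geq k}(a_jgX)\cong a_j\tau_{\geq k}(gX).
\]
Also $H^0(a_jgX)\in\thick(H^0(gX)\oplus S_j)$ by (T2). Therefore $k(a_jg)\geq k$, and equality holds by maximality. We replace $g$ by $a_jg$ and repeat. By Lemma \ref{lem:raise}(3), applied to $\tau_{\geq k}(gX)$, the process stops.

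\emph{Step 3.} Put $N=H^0(gX)$ and $U=H^k(gX)$, where $U$ is now $J$-socle-free. The module $H^{-L}(gX)$ is either $U$ or orthogonal to all $S_j$, $j\in J$. So $g$ is high.

Let $\mathcal M$ be any finite set of submodules of $N$ lying in $\cA_J$ which realises all dimension vectors of such submodules. Note that $0\in\mathcal M$. By \eqref{eq:interior}, we can write $y(g)=\sum_{M\in\mathcal M}p_M[M]$ with all $p_M>0$ and $\sum p_M=1$. Thus
\[
h=\sum_{M\in\mathcal M}p_M([N]-[M]).
\]
By Lemma \ref{lem:vanishing} and \eqref{eq:Euler}, $([U],[N])=\hom(U,N)$. For $M\in\mathcal M$ we have $\Hom(M,U)=0$, so $([U],[M])=\hom(U,M)-\ext^1(U,M)$. Since $h$ is antidominant,
\[
0\ \geq\ ([U],h)=\sum_{M\in\mathcal M}p_M\bigl(\hom(U,N)-\hom(U,M)+\ext^1(U,M)\bigr).
\]
Each term is nonnegative, because $M\subset N$. So each term vanishes.

The term $M=0$ gives $\Hom(U,N)=0$. With Lemma \ref{lem:vanishing} and \eqref{eq:CY}, this shows that $U\perp N$. It also gives $\Hom(U,M)=0$, and then the other terms show that $U\perp M$ for all $M\in\mathcal M$. As $\mathcal M$ may contain any prescribed submodule, $U$ is orthogonal to all submodules of $N$ lying in $\cA_J$.

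For $j\in J$ we have $y(g)_j>0$, so $S_j$ is a composition factor of some $M\in\mathcal M$. It is therefore a quotient of one such submodule by another, and $U\perp S_j$. Hence $k(g)>k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semibrick}]
Replace $X$ by some $gX[n]$ so that $X\in\cD^{[-L,0]}$ with $L\geq0$ as small as possible. Suppose that $L\geq1$. Then \eqref{eq:star} holds. By Lemma \ref{lem:minorant}, there is an admissible $g$ with $|h(g)|$ minimal. By Proposition \ref{prop:nonempty}, there is $g'\in R(g)^-$. If $h(g)\neq0$, then $|h(g')|<|h(g)|$ by Lemma \ref{lem:cell}(1). If $h(g)=0$, then $g'X\in\cD^{[-L,-1]}$. Both contradict minimality, so $L=0$.
\end{proof}

\subsection{Hearts and braid groups}
Next we describe all length hearts of $\cD$.

\begin{theorem}\label{thm:hearts}
The map $(g,n)\mapsto g\cA[n]$ is a bijection from $B\times\Z$ to the set of length hearts of bounded t-structures on $\cD$.
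\end{theorem}

We first separate the shift from the braid group.

\begin{lemma}\label{lem:shift}
If $g\cA=\cA[n]$, then $n=0$.
\end{lemma}
\begin{proof}
The object $g\Pi$ is gradable, and $\Hom(g\Pi,S_j[m])=0$ for $m\neq n$. By Lemma \ref{lem:Nakayama}, its cohomology is concentrated in degree $-n$. By \eqref{eq:twist}, each twist changes the cohomology of a perfect complex by a finite-dimensional amount. So $H^0(g\Pi)$ is infinite-dimensional, and $n=0$.
\end{proof}

We regard $B$ as a graph with edges $\{g,a_ig\}$. The next three results use the setting of Section \ref{ss:semibrick}, including \eqref{eq:star}.

\begin{proposition}\label{prop:connected}
The lower part of every cell is a connected subgraph of $B$.
\end{proposition}
\begin{proof}
Let $R$ have type $J$ and height $h$, and let $g_1,g_2\in R^-$.

Suppose that $h=0$. By Lemma \ref{lem:join}, there are $b_1,b_2\in B_J^+$ such that $b_1g_1=b_2g_2$ and $b_1g_1X\in\cD^{\leq-1}$. Words for $b_1$ and $b_2$ give paths from $g_1$ and $g_2$ to this element. By (T1), both paths lie in $R^-$.

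Now let $h\neq0$. For high $g\in R$, put
\[
P(g)=\{a_w^{-1}g\mid w\in W_J\}\cap R^-.
\]
By \eqref{eq:F}, $a_w^{-1}g\in P(g)$ if and only if $C_w$ meets $\Omega=\{\theta\mid F_g(\theta)<0\}$. The set $\Omega$ is open and convex, and adjacent chambers give adjacent elements of $B$. Following a generic segment in $\Omega$, we see that $P(g)$ is connected or empty.

Let $g$ be high, and let $a_ig$ be admissible for some $i\in J$. Then $a_ig$ is high by Lemma \ref{lem:raise}(2). We claim that
\begin{equation}\label{eq:overlap}
P(g)\neq\varnothing\ \Longrightarrow\ P(g)\cap P(a_ig)\neq\varnothing.
\end{equation}
Put $N=H^0(gX)$ and $y=y(g)$. By Lemma \ref{lem:raise}(1), $\Hom(N,S_i)=0$. Choose $\theta\in\Omega$ with $\theta(\alpha_i)\neq0$, and suppose first that $\theta(\alpha_i)<0$. For a submodule $M\subset N$ in $\cA_J$, let $M^+/M\cong S_i^r$ be the $S_i$-socle of $N/M$. By \eqref{eq:Euler},
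\[
(y-[M],\alpha_i)=([N/M],\alpha_i)\leq r.
\]
Therefore
\[
\theta\bigl(s_i(y-[M])\bigr)\leq\theta(y-[M])-r\theta(\alpha_i)=\theta(y-[M^+])\leq F_g(\theta).
\]
So $\theta\circ s_i\in\Omega$, and we may assume that $\theta(\alpha_i)>0$. Choose $w$ with $\theta\in C_w$. Then $w^{-1}\alpha_i$ is a positive root, so $a_{s_iw}=a_ia_w$. The element $a_w^{-1}g=a_{s_iw}^{-1}(a_ig)$ lies in both $P(g)$ and $P(a_ig)$. This proves \eqref{eq:overlap}.

By Lemma \ref{lem:cell}(2), there are high elements $g_1',g_2'$ with $g_1\in P(g_1')$ and $g_2\in P(g_2')$. By Lemma \ref{lem:join} and (T1), we can pass from $g_1'$ and from $g_2'$ to a common element by applying generators $a_i$ with $i\in J$, through admissible elements. Applying \eqref{eq:overlap} along these two paths connects $g_1$ to $g_2$ in $R^-$.
\end{proof}

If $g$ and $g'=a_i^{\pm1}g$ are admissible, then $x(g)$ and $x(g')$ differ only at $i$. So they are comparable, and so are $h(g)$ and $h(g')$.

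\begin{lemma}\label{lem:edge}
Let $g$ and $g'=a_i^{\pm1}g$ be admissible, with $x(g')\leq x(g)$. Then $R=B_{J(g)\cup\{i\}}g$ is a cell of height $h(g)$, and $R(g)^-\subset R^-$. If $h(g')=h(g)$, then $R(g')^-\subset R^-$. Otherwise $g'\in R^-$.
\end{lemma}
\begin{proof}
Write $\{g,g'\}=\{c,a_i^{-1}c\}$. Lemma \ref{lem:torsion}(1) gives $x(a_i^{-1}c)=s_ix(c)+r\alpha_i$ with $r\geq0$. Hence $(x(g)+x(g'),\alpha_i)\geq0$. Since $x(g)-x(g')$ is a nonnegative multiple of $\alpha_i$, we get $(x(g),\alpha_i)\geq0$.

Suppose that $i\notin J(g)$. Then both $(h(g),\alpha_i)$ and $(x(g)-h(g),\alpha_i)$ are nonpositive, so both vanish. The second equality says that $i$ is not adjacent to $J(g)$, so $J(g)\cup\{i\}$ is Dynkin. Thus $R$ is a cell of height $h(g)$ in all cases, and it contains $R(g)$. If $h(g')=h(g)$, then $J(g')\subset J(g)$ and $R(g')\subset R$. Otherwise $g'\in R^-$ by Lemma \ref{lem:cell}(1).
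\end{proof}

\begin{proposition}\label{prop:peak}
Let $g,g'$ be admissible with $x(g)=x(g')=0$. If they are joined by a path of admissible elements, then they are joined by such a path along which $x=0$.
\end{proposition}
\begin{proof}
Let $H$ be the maximum of $|h|$ on the path, and suppose that $H>0$. Consider consecutive vertices $g_0,g_1,\ldots,g_{r+1}$ with $r\geq1$, such that $|h|=H$ at $g_1,\ldots,g_r$ and $|h|<H$ at $g_0$ and $g_{r+1}$. The elements $g_1,\ldots,g_r$ have a common height $h$. Let $R_m$ be the cell of height $h$ which Lemma \ref{lem:edge} attaches to the edge $\{g_m,g_{m+1}\}$. Then $g_0\in R_0^-$ and $g_{r+1}\in R_r^-$. For $1\leq m\leq r$, Proposition \ref{prop:nonempty} gives
\[
\varnothing\neq R(g_m)^-\subset R_{m-1}^-\cap R_m^-.
\]
By Proposition \ref{prop:connected}, $g_0$ and $g_{r+1}$ are joined by a path in $\bigcup_mR_m^-$. On this path $|h|<H$, by Lemma \ref{lem:cell}(1). Replacing all such segments lowers $H$. Since $H\in\frac1d\Z$, we reach $H=0$ after finitely many steps.

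When $H=0$, all edges of the path give cells of height $0$. The lower parts of consecutive cells meet as above, and the first and last contain $g$ and $g'$. Their union is connected, and $x=0$ on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hearts}]
Let $\cH$ be a length heart. It has finitely many simple objects, since $K_0(\cH)\cong\Z^{Q_0}$. Their direct sum $X$ is a semibrick complex with $\thick(X)=\cD$. An orthogonal decomposition of $X$ would decompose $\cD$, and so divide the $S_i$ into two orthogonal sets. As $Q$ is connected, $X$ is connected. By Theorem \ref{thm:semibrick}, $g\cH\subset\cA[n]$ for some $g$ and $n$, and hence $g\cH=\cA[n]$. This proves surjectivity.

By Lemma \ref{lem:shift}, it remains to show that $g\cA=\cA$ implies $g=1$. Put $S=\bigoplus_iS_i$. Choose a path from $1$ to $g$, and integers $p\leq0\leq q$ such that $cS\in\cD^{[p,q]}$ for every $c$ on the path.

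If $q>0$, take $X=S[q]$ and $L=q-p$. Condition \eqref{eq:star} holds by Lemma \ref{lem:shift}. Proposition \ref{prop:peak} gives a new path for which $q$ can be replaced by $q-1$. So we may assume that $q=0$.

The functor $D$ and the isomorphism $\Pi\cong\Pi^{\rm op}$ give a duality of $\cD$. It fixes each $S_i$, exchanges $\cD^{\leq k}$ with $\cD^{\geq-k}$, and exchanges $a_i$ with $a_i^{-1}$ by \eqref{eq:twist}. The dual argument therefore raises $p$ to $0$.

Now $cS\in\cA$ for every $c$ on the path. This forces $c\cA=\cA$ and $cS\cong S$. But $a_i^{\pm1}S\notin\cA$, so the path has no edges. Thus $g=1$.
\end{proof}

\subsection{Silting objects and braid groups}
We now pass from hearts to silting objects.

\begin{theorem}\label{thm:silting}
\begin{itemize}
\item[(1)] The map $B\times\Z\to\silt\hPi$, $(a,n)\mapsto(I_a\Lo_\Pi\hPi)[n]$, is bijective.
\item[(2)] For every silting object $T\in\per\Pi$, there is a unique $(a,n)\in B\times\Z$ with $\cH_T=\cH_{I_a[n]}$.
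\item[(3)] If $T$ is gradable, or if $Q$ is extended Dynkin, then $T$ is equivalent to this $I_a[n]$.
\end{itemize}
\end{theorem}

Two lemmas are needed to deal with modules which are not nilpotent. We call $Y$ \emph{rigid} if $\Hom(Y,Y[1])=0$.

\begin{lemma}\label{lem:rigid}
Let $Y\in\per\Pi$ be rigid.
\begin{itemize}
\item[(1)] If $Y\in\Dfd(\Pi)$, then $Y\in\cD$.
\item[(2)] Suppose that $\Hom(Y,S_j[m])=0$ for all $j$ and all $m\neq0$. Then $\Hom(Y,E[m])=0$ for all finite-dimensional modules $E$ and all $m\neq0$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\varepsilon=s-1$ and $A_r=K[s]/(\varepsilon^r)$. Let $\rho$ be the automorphism of $\Pi\otimes A_r$ which multiplies a path of length $l$ by $s^l$. Represent $Y$ by a bounded complex of finitely generated projectives, with differential $\partial$.

Twisting $Y\otimes A_r$ by $\rho$ gives a complex of projectives which reduces to $Y$ modulo $\varepsilon$. So it is isomorphic to a complex with the terms of $Y\otimes A_r$ and a differential $\partial+\varepsilon\partial_1+\varepsilon^2\partial_2+\cdots$. The first nonzero $\partial_l$ is a cocycle of degree $1$ in $\Hom^\bullet(Y,Y)$. By rigidity it is a coboundary, and it is removed by conjugation with a map $1+\varepsilon^lu$. Repeating this, we get
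\begin{equation}\label{eq:invariant}
(Y\otimes A_r)^\rho\cong Y\otimes A_r\qquad(r\geq1).
\end{equation}

(1) Let $M$ be a cohomology module of $Y$, and let $p$ be a path of length $l>0$. By \eqref{eq:invariant}, $p$ and $s^lp$ have the same characteristic polynomial on $M\otimes A_r$ for all $r$. So $p$ acts nilpotently on $M$. By Levitzki's theorem, a semigroup of nilpotent matrices is simultaneously strictly triangularisable. Hence $M$ is nilpotent.

(2) Let a path of length $l$ act on $E\otimes K[s]$ as $s^l$ times its action on $E$. Then $C=\Hom^\bullet_\Pi(Y,E\otimes K[s])$ is a bounded complex of finitely generated free $K[s]$-modules. At $s=0$ the module becomes a direct sum of modules $S_j$, so the fibre of $C$ at $0$ has cohomology only in degree $0$. Therefore $H^mC$ is torsion for $m\neq0$, and $\dim_KH^m(C\otimes_{K[s]}A_r)$ is bounded independently of $r$. By \eqref{eq:invariant}, this dimension equals $r\dim_K\Hom(Y,E[m])$.
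\end{proof}

\begin{lemma}\label{lem:restrict}
The t-structure on $\Dfd(\Pi)$ defined by a silting object $T\in\per\Pi$ restricts to a t-structure on $\cD$ with length heart.
\end{lemma}
\begin{proof}
We use Mukai's lemma (compare \cite{HMS}): if $Y'\to Y\to Y''\to Y'[1]$ is a triangle in $\Dfd(\Pi)$ with $Y$ rigid and $\Hom(Y',Y'')=0$, then $Y'$ and $Y''$ are rigid. Indeed, $\Hom(Y'',Y'[2])=0$ by \eqref{eq:CY}. So any $\varphi\colon Y'\to Y'[1]$ extends to a morphism of triangles, whose middle component $Y\to Y[1]$ vanishes. Then $\varphi$ factors through a map $Y'\to Y''$, so $\varphi=0$. The argument for $Y''$ is dual.

It follows that the cohomology objects of each $S_i$ with respect to $\cH_T$ are rigid. We claim that the composition factors of any rigid $M\in\cH_T$ lie in $\cD$. Let $E$ be a simple subobject of $M$, and let $M'$ be the largest subobject of $M$ filtered by copies of $E$. Then $\Hom(M',M/M')=0$, so $M'$ and $M/M'$ are rigid. By Lemma \ref{lem:rigid}(1), $M'\in\cD$.

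Suppose that $E\notin\cD$, and let $k$ be maximal such that the module $H^kE$ is not nilpotent. For an epimorphism $M'\to E$ in $\cH_T$, the map $H^kM'\to H^kE$ has nilpotent cokernel. So $H^kM'$ is not nilpotent, a contradiction. The claim follows by induction on length.

Let $\Sigma$ be the set of composition factors of the $\cH_T$-cohomology objects of all $S_i$. The objects whose $\cH_T$-cohomology has all composition factors in $\Sigma$ form a thick subcategory which is closed under truncation. It contains the $S_i$ and is contained in $\cD$, so it equals $\cD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:silting}]
Let $\Lambda$ be $\Pi$ or $\hPi$. The silting object $a^{-1}\Lambda[n]$ induces the heart $a^{-1}\cA[n]$ on $\cD$. By Theorem \ref{thm:hearts}, this heart determines $(a,n)$. This gives injectivity in (1) and uniqueness in (2).

Let $T\in\per\Lambda$ be silting. By Section \ref{ss:silting} and Lemma \ref{lem:restrict}, $\cH_T\cap\cD$ is a length heart of $\cD$. So it equals $a^{-1}\cA[n]$ for some $(a,n)$. Replacing $T$ by $aT[-n]$, we may assume that
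\[
\Hom(T,S_j[m])=0\qquad\text{for all $j$ and all }m\neq0.
\]
If $\Lambda=\hPi$ or $T$ is gradable, then $T$ is projective by Lemma \ref{lem:Nakayama}, and hence equivalent to $\Lambda$. This proves (1) and the first case of (3). For any silting $T\in\per\Pi$, Lemma \ref{lem:rigid}(2) gives $\cH_\Pi\subset\cH_T$. The two hearts are therefore equal, which proves (2).

Finally, let $Q$ be extended Dynkin. Then $\Pi$ is a finitely generated algebra satisfying a polynomial identity \cite{BGL}. So its simple left and right modules are finite-dimensional \cite[Section 13.10]{MR}. The highest nonzero cohomology $H^kT$ is finitely generated, so it has a simple quotient $E$. Then $\Hom(T,E[-k])\neq0$, whence $k=0$.

The same argument applies to the complex $T^*=\RHom(T,\Pi)$ of left modules, because $\RHom(T^*,DE)\cong D\RHom(T,E)$. It shows that $\Hom(T,\Pi[m])=0$ for $m>0$. A perfect complex with this property and with no cohomology in positive degrees is a projective module. So $T$ is equivalent to $\Pi$.
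\end{proof}

\begin{remark}\label{rem:open}
The last two paragraphs use only that every nonzero finitely presented left or right $\Pi$-module has a nonzero finite-dimensional quotient. If this holds for a wild quiver, then $B\times\Z\to\silt\Ga$ is bijective for that quiver as well. We have not been able to decide whether it does.
\end{remark}

\subsection{Spherical objects and stability conditions}
We end with two applications. The first is a non-Dynkin counterpart of the classification in \cite{BDL,HW1}.

\begin{corollary}\label{cor:spherical}
Every $2$-spherical object of $\Dfd(\Ga)$ is isomorphic to $gS_i$ for some $g\in B$ and $i\in Q_0$.
\end{corollary}
\begin{proof}
Such an object lies in $\cD$ by Lemma \ref{lem:rigid}(1), and it is a connected semibrick complex. By Theorem \ref{thm:semibrick}, its $B\times\Z$-orbit contains a module. Let $M$ be one of least dimension. Since $([M],[M])=2$, there is $i$ with $([M],\alpha_i)>0$.

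Suppose that $M\not\cong S_i$. As $\End(M)=K$, one of $\Hom(S_i,M)$ and $\Hom(M,S_i)$ vanishes. By Lemma \ref{lem:torsion}(1) or Lemma \ref{lem:raise}(1), one of $a_i^{-1}M$ and $a_iM$ is a module. Its dimension vector $s_i[M]$ is smaller than $[M]$, a contradiction. So $M\cong S_i$. The shift is absorbed by $a_iS_i\cong S_i[-1]$.
\end{proof}

Now let $K=\mathbb{C}$, and let $Q$ be extended Dynkin with minimal imaginary root $\delta$. Then $\cD$ is equivalent to the derived category of coherent sheaves on the minimal resolution of the corresponding Kleinian singularity, with support on the exceptional fibre. Let $\Stab(\cD)$ be the space of stability conditions with the support property.

We use the following results of Bridgeland \cite[Theorem 1.3 and the paragraph after it]{Br}. The component $\Stab_0(\cD)$ containing the stability conditions with heart $\cA$ is preserved by twists and shifts. It is a regular covering of $\widehat{\mathfrak h}^{\rm reg}/\widehat W$, the complement of the affine root hyperplanes modulo the affine Weyl group. The fundamental group of this space is $B\times\Z$, and it acts on the covering through the twists and the shift $[2]$.

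\begin{corollary}\label{cor:stab}
The space $\Stab(\cD)$ is connected and contractible.
\end{corollary}
\begin{proof}
Take a stability condition with central charge $Z$. After a small deformation and the action of $\mathbb{C}$, we may assume that $Z(\delta)=\sqrt{-1}$. A stable object $E$ satisfies $([E],[E])=2-\ext^1(E,E)\leq2$. The form is positive definite on $\Z^{Q_0}/\Z\delta$, so the classes of stable objects lie in finitely many cosets of $\Z\delta$.

After a small generic rotation, there is therefore $\varepsilon>0$ such that $|\operatorname{Im}Z(E)|\geq\varepsilon$ for all stable $E$. Then $\operatorname{Im}Z\geq\varepsilon$ on all nonzero objects of the heart, so the heart is a length heart. By Theorem \ref{thm:hearts}, it equals some $g\cA[n]$. Hence $\Stab(\cD)=\Stab_0(\cD)$.

By Theorem \ref{thm:hearts} again, no nontrivial element of $B\times\Z$ acts trivially on $\Stab_0(\cD)$. So the covering is universal. The space $\widehat{\mathfrak h}^{\rm reg}$ is the product of $\mathbb{C}^*$ with the complement of a complexified affine reflection arrangement. That complement is aspherical by the theorem of Paolini and Salvetti \cite{PS}. Thus $\Stab(\cD)$ is contractible.
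\end{proof}

\begin{thebibliography}{BIRS}
\bibitem[AI]{AI} T.~Aihara, O.~Iyama, \emph{Silting mutation in triangulated categories}, J. London Math. Soc. (2) \textbf{85} (2012), 633--668.

\bibitem[BGL]{BGL} D.~Baer, W.~Geigle, H.~Lenzing, \emph{The preprojective algebra of a tame hereditary Artin algebra}, Comm. Algebra \textbf{15} (1987), 425--457.

\bibitem[BDL]{BDL} A.~Bapat, A.~Deopurkar, A.~Licata, \emph{Spherical objects and stability conditions on 2-Calabi--Yau quiver categories}, Math. Z. \textbf{303} (2023), Paper No. 13.

\bibitem[BKT]{BKT} P.~Baumann, J.~Kamnitzer, P.~Tingley, \emph{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. IH\'ES \textbf{120} (2014), 113--205.

\bibitem[BT]{BT} C.~Brav, H.~Thomas, \emph{Braid groups and Kleinian singularities}, Math. Ann. \textbf{351} (2011), 1005--1017.

\bibitem[Br]{Br} T.~Bridgeland, \emph{Stability conditions and Kleinian singularities}, Int. Math. Res. Not. IMRN (2009), 4142--4157; arXiv:math/0508257.

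\bibitem[BS]{BS} E.~Brieskorn, K.~Saito, \emph{Artin-Gruppen und Coxeter-Gruppen}, Invent. Math. \textbf{17} (1972), 245--271.

\bibitem[BIRS]{BIRS} A.~B.~Buan, O.~Iyama, I.~Reiten, J.~Scott, \emph{Cluster structures for 2-Calabi--Yau categories and unipotent groups}, Compos. Math. \textbf{145} (2009), 1035--1079.

\bibitem[HRS]{HRS} D.~Happel, I.~Reiten, S.~O.~Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. \textbf{120} (1996), no. 575.

\bibitem[HW1]{HW1} W.~Hara, M.~Wemyss, \emph{Spherical objects in dimensions two and three}, arXiv:2205.11552.

\bibitem[HW2]{HW2} W.~Hara, M.~Wemyss, \emph{Spherical and semibrick classifications}, arXiv:2509.02009.

\bibitem[HMS]{HMS} D.~Huybrechts, E.~Macr\`i, P.~Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. \textbf{144} (2008), 134--162.

\bibitem[IUU]{IUU} A.~Ishii, K.~Ueda, H.~Uehara, \emph{Stability conditions on $A_n$-singularities}, J. Differential Geom. \textbf{84} (2010), 87--126.

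\bibitem[IU]{IU} A.~Ishii, H.~Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. \textbf{71} (2005), 385--435.

\bibitem[K]{K} B.~Keller, \emph{Deriving DG categories}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{27} (1994), 63--102.

\bibitem[KM]{KM} Y.~Kimura, Y.~Mizuno, \emph{Two-term tilting complexes for preprojective algebras of non-Dynkin type}, arXiv:1908.02424.

\bibitem[MR]{MR} J.~C.~McConnell, J.~C.~Robson, \emph{Noncommutative Noetherian rings}, Graduate Studies in Mathematics 30, Amer. Math. Soc., 2001.

\bibitem[MY]{MY} Y.~Mizuno, D.~Yang, \emph{Derived preprojective algebras and spherical twist functors}, arXiv:2407.02725.

\bibitem[O1]{O1} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Parabolic intersections in Artin groups}, preprint, September 2026, github.com/openai/math.

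\bibitem[PS]{PS} G.~Paolini, M.~Salvetti, \emph{Proof of the $K(\pi,1)$ conjecture for affine Artin groups}, Invent. Math. \textbf{224} (2021), 487--572.

\bibitem[ST]{ST} P.~Seidel, R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001), 37--108.
\end{thebibliography}
\end{document}
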